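# Large time behavior of the BGK equation far from equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the return to equilibrium for the nonlinear BGK equation in a periodic box, with initial data of any size. In one and two space dimensions, every solution whose datum lies in some $L^p$, $p>1$, and has a moment of order larger than two converges exponentially fast to the global Maxwellian in relative entropy. No smallness, smoothness or uniform-in-time bound is assumed, and the rate does not depend on the datum. We show that this statement is false in three dimensions, where some finite entropy solutions do not converge exponentially. There we recover exponential decay under a single bound in $L^p$, $p>6/5$. The proofs combine the entropy inequality with a Poincaré–Wirtinger inequality for the square root of the solution and with a gain of integrability.

## 1. Introduction

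This paper concerns the relaxation of a gas described by the BGK model [2]. The H theorem suggests that the gas tends to a global Maxwellian. Turning this into a rate is difficult, because the entropy production only measures the distance to the local Maxwellians. Their density, velocity and temperature are unknown functions of time and position, which may concentrate or degenerate. We control them without any assumption on the solution when the space dimension is at most two.

Let $1\le n\le d$ be integers, let $\mathbb T=\mathbb R^n/\mathbb Z^n$, and let $\kappa>0$ be the Knudsen number. For $v\in\mathbb R^d$, set $\hat v=\kappa(v_1,\dots,v_n)$. The unknown $f(t,x,v)\ge0$ solves
$$
\partial_tf+\hat v\cdot\nabla_xf=M-f\quad\text{in }(0,\infty)\times\mathbb T\times\mathbb R^d,\qquad f(0)=f_0, \tag{1.1}
$$
where
$$
M=\frac{\rho}{(2\pi T)^{d/2}}e^{-|v-u|^2/(2T)},\qquad (\rho,\ \rho u,\ d\rho T)=\int (1,\ v,\ |v-u|^2)\,f\,dv ,
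$$
and $M=0$ where $\rho=0$. The cases $d=3$, $n\in\{1,2\}$ describe slab and planar flows of a three-dimensional gas. The datum is subject to two assumptions.

**(A1)** $f_0\ge0$ and $\iint(1,v,|v|^2)f_0\,dx\,dv=(1,0,d)$.

**(A2)** $\iint(f_0^p+|v|^qf_0)\,dx\,dv\le B$ for some $p>1$, $q>2$ and $B<\infty$.

Assumption (A1) is a normalization, obtained by scaling and a Galilean change of frame. The equilibrium is then $\mu(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$.

Global weak solutions of the BGK equation were built by Perthame [15]. On the torus, Perthame and Pulvirenti [16] proved existence and uniqueness for bounded data, with estimates that grow exponentially in time. For large times, the compactness argument of Desvillettes [5] gives convergence to a Maxwellian along subsequences, without a rate. Exponential rates are known near equilibrium, see Yun [19]. Bae, Ko, Lee and Yun [1] extended them to data that may be large in a weighted $L^\infty$ norm, provided the relative entropy is small enough.

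Far from equilibrium, the quantitative theory of collisional equations conserving mass, momentum and energy is conditional. The method of Desvillettes and Villani [6, 18] gives the rate $O(t^{-\infty})$ under uniform-in-time smoothness, moment and positivity bounds. For hard spheres, Gualdani, Mischler and Mouhot [9] improved the rate to an exponential one under hypotheses of the same kind. The recent advances on entropy hypocoercivity [4, 12, 13] concern collision operators that conserve only mass. To our knowledge, no rate was known for general large solutions of (1.1), in any dimension.

Our main result, Theorem 3.4, gives an exponential rate for all solutions when $n\le2$. Theorem 4.2 shows that it cannot be extended to $n=3$. Theorem 4.1 gives the decay for $n\ge3$ under one integrability bound, and also for unbounded data with small entropy.

The first step of the proof follows the work of Cancès, Chainais-Hillairet, Herda and Krell [3] on finite volume schemes for convection-diffusion equations. They bound the entropy dissipation from below by a quadratic form in the square root of the density. They then pass from this form to the entropy by combining a Poincaré–Wirtinger inequality with a gain of integrability. They also use truncated convex entropies to bound the large values of the solution. Our later steps resemble these. Since (1.1) has no diffusion in $x$, both inequalities must now be supplied by free transport.

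Several tools are classical. We use velocity averaging [8], and a comparison with the undamped flow in the spirit of [10, 11]. Square roots and dispersion were used for hydrodynamic limits of the BGK equation in [17]. Our bounds on $M$ in terms of $f$ are variants of those in [16], and the use of Duhamel's formula for lower bounds is standard, see [14].

The main new point is the gain of integrability, which also explains the role of the dimension. Particles arriving from the rest of the box keep the pressure $\rho T$ away from zero. Particles emitted by a cloud of density $\rho\gg1$ therefore spread over a volume $T^{n/2}\gtrsim\rho^{-n/2}$. The cloud itself occupies a volume $o(1/\rho)$, so they escape from it when $n\le2$.

**Outline of the paper.** Section 2 defines solutions and collects *a priori* estimates. Section 3 proves the exponential decay for $n\le2$, and Section 4 treats higher dimensions. The functional inequalities used in both sections are proved in Section 5.

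## 2. The BGK equation: presentation and *a priori* estimates

The letters $C$ and $c$ denote positive constants depending only on $n,d,\kappa$. This dependence is always left implicit, and any other dependence is indicated.

### 2.1. Solutions

Write $S_t\phi(x,v)=\phi(x-t\hat v,v)$, $\langle v\rangle^2=1+|v|^2$ and $L^1_2=L^1(\langle v\rangle^2dx\,dv)$. A *solution* is a nonnegative $f\in C([0,\infty);L^1_2)$ such that $f(0)=f_0$ and, for $0\le s\le t$,
$$
f(t)=e^{-(t-s)}S_{t-s}f(s)+\int_s^te^{-(t-r)}S_{t-r}M(r)\,dr . \tag{2.1}
$$
Integrating (2.1) against $1$, $v$ and $|v|^2$ shows that mass, momentum and energy are conserved.

We recall the existence theorem of [16]. Suppose that $f_0$ is bounded below by a Maxwellian independent of $x$, and that $\langle v\rangle^rf_0\in L^\infty$ for some $r>d+2$. Then there is a unique solution for which $\langle v\rangle^rf$ is bounded on finite time intervals. The case $n<d$ follows from the case $n=d$ by uniqueness. Our estimates apply to every solution, however it is obtained.

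The weights in (2.1) add up to one. Hence, if $\Psi(z,v)\ge0$ is convex in $z$, Jensen's inequality gives
$$
\Psi(f(t),v)\le e^{-(t-s)}S_{t-s}\Psi(f(s),v)+\int_s^te^{-(t-r)}S_{t-r}\Psi(M(r),v)\,dr . \tag{2.2}
$$

### 2.2. Local Maxwellians

We denote the energy density, the conserved variables and the peak of $M$ by
$$
E=\rho(|u|^2+dT),\qquad V=(\rho,\rho u,E),\qquad K=\rho(2\pi T)^{-d/2}.
$$
At equilibrium, $V=V_\infty=(1,0,d)$. Note that
$$
\rho^{d+2}=K^2(2\pi\rho T)^d. \tag{2.3}
$$
The local relative entropy $h=\int\big(M\log\frac M\mu-M+\mu\big)dv$ satisfies
$$
h=(\rho\log\rho-\rho+1)+\rho\,\beta(u,T)\ \le\ \rho\log\big((2\pi)^{d/2}K\big)+\tfrac12E+1, \tag{2.4}
$$
where $\beta=\frac12|u|^2+\frac d2(T-1-\log T)\ge0$. Finally, let
$$
\mathcal N=\{\tfrac12\le\rho\le2,\ |u|\le1,\ \tfrac12\le T\le2\},\qquad \bar\mu(v)=3e^{-|v|^2/8}.
$$

**Lemma 2.1.** *The following hold pointwise in $(t,x)$.*

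**i)** *There is $c_0\in(0,1)$, depending only on $d$, such that*
$$
\rho\le2\int_{|v-u|^2\le4dT}(f-c_0K)_+\,dv .
$$

**ii)** *In $\mathcal N$, one has $K<2$ and $M\le\bar\mu$.*

**iii)** *Outside $\mathcal N$, one has $1+\rho+E+\rho\log_+K\le Ch$.*

*Proof.* By Chebyshev's inequality, $f$ has mass at least $3\rho/4$ in the ball $|v-u|^2\le4dT$. The volume of this ball is $C\rho/K$. This gives i), with $c_0$ such that $Cc_0\le1/4$.

Item ii) follows from $|v-u|^2\ge|v|^2/2-1$. By (2.4), the left-hand side of iii) is always at most $C(1+h)$, and $h\ge c$ outside $\mathcal N$. ∎

From now on $f$ is a solution whose datum satisfies (A1)–(A2). We fix $\varepsilon>0$ with
$$
\varepsilon<\frac1{2d+4},\qquad \frac{\varepsilon}{p-1}+\frac2q\le1 .
$$

**Lemma 2.2.** *Let $P(t)=\iint f(t)^p$. For some $b_p>0$ and all $0\le s\le t$,*
$$
\int\rho K^{p-1}(t)\,dx\le C_pP(t),\qquad P(t)\le e^{b_p(t-s)}P(s), \tag{2.5}
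$$
$$
\iint\langle v\rangle^2f^{1+\varepsilon}(t)\,dx\,dv+\int\rho(1+|u|^2)K^\varepsilon(t)\,dx\le C_{p,q}(1+B)e^{C_{p,q}t}. \tag{2.6}
$$

*Proof.* For $k>0$, Lemma 2.1 i) gives
$$
\int(M-k)_+dv\le\rho\mathbf 1_{K\ge k}\le2\int(f-c_0k)_+dv .
$$
Integrating the second inequality against $k^{p-2}dk\,dx$ proves the first part of (2.5).

Let $a_k=\iint(f-k)_+\le1$. By (2.2), $a_k(t)\le a_k(s)+2\int_s^ta_{c_0k}$. Gronwall's lemma applies to the bounded function $\int_0^Nk^{p-2}a_k\,dk$. Letting $N\to\infty$ gives the second part of (2.5).

Next, let $\phi_N$ be the $C^1$ convex function equal to $z^{q/2}$ on $[0,N]$ and affine beyond $N$. It satisfies $\phi_N(az)\le a^{q/2}\phi_N(z)$ for $a\ge1$. Moreover $|u+\sqrt T\xi|^2\le(1+|\xi|)^2E/\rho$. With Jensen's inequality,
$$
\int\phi_N(|v|^2)M\,dv\le C_q\,\rho\,\phi_N(E/\rho)\le C_q\int\phi_N(|v|^2)f\,dv .
$$
So (2.1) and Gronwall's lemma give $\iint|v|^qf(t)\le Be^{C_qt}$.

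By the choice of $\varepsilon$, one has $z^\varepsilon\langle v\rangle^2\le z^{p-1}+\langle v\rangle^q$ for $z\ge0$. Since also $\rho|u|^q\le\int|v|^qf\,dv$, we obtain (2.6). ∎

### 2.3. Entropy estimate

The relative entropy and its dissipation are
$$
H(t)=\iint f\log\frac f\mu\,dx\,dv,\qquad D(t)=\iint f\log\frac fM\,dx\,dv .
$$
By Lemma 2.2, $H$ is locally bounded, and $H(0)\le C+B/(p-1)$. Since $\log(M/\mu)$ is a combination of $1$, $v$ and $|v|^2$, we have $H=D+\int h\,dx$. The inequality $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$ gives
$$
\|\sqrt f-\sqrt M\|_{L^2}^2\le D,\qquad\|\sqrt f-\sqrt\mu\|_{L^2}^2\le H . \tag{2.7}
$$

**Proposition 2.3.** *For $0\le s\le t$, one has $H(t)+\int_s^tD\le H(s)$.*

*Proof.* Apply (2.2) to $\Psi=z\log(z/\mu)-z+\mu$. This gives
$$
H(t)\le y(t):=e^{-(t-s)}H(s)+\int_s^te^{-(t-r)}(H-D)(r)\,dr .
$$
Then $y'=H-D-y\le-D$ and $y(s)=H(s)$. ∎

### 2.4. A lower bound on the pressure

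In the sequel $t_0\ge2$ and $H_*\ge1$ are such that $H(t_0-2)\le H_*$. Constants marked with a star may depend on $H_*$.

**Lemma 2.4.** *For $t\ge t_0$ and almost every $x$, one has $\rho\ge c_*$ and $\rho T\ge c_*$. Consequently,*
$$
T^{-1}\le C_*K^{2/(d+2)},\qquad K^{2/(d+2)}\le C_*\rho . \tag{2.8}
$$

*Proof.* Let $s\ge t_0-2$ and $N=e^{1+8H_*}$. By (2.4), the sets $\{\rho\le\frac12\}$, $\{\rho\ge N\}$ and $\{\beta\ge8H_*\}$ carry masses at most $\frac12$, $\frac18$ and $\frac18$ at time $s$. The complement $G_s$ of their union thus has measure at least $1/(4N)$.

For $x\in G_s$, the parameters $(\rho,u,T)$ lie in a compact set depending only on $H_*$. Hence $M(s,x,\cdot)\ge c_*$ on the cube $Q=[0,1/\kappa]^d$. By (2.1),
$$
f(t,x,v)\ge f_b(v):=c_*\mathbf 1_Q(v)\int_1^2\mathbf 1_{G_{t-r}}(x-r\hat v)\,dr .
$$
For $r\in[1,2]$, the points $x-r\hat v$ with $v\in Q$ cover $\mathbb T$. Therefore $\int\mathbf 1_Q(v)\mathbf 1_{G_{t-r}}(x-r\hat v)\,dv\ge c|G_{t-r}|$.

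So $f_b\le C_*$ and $\int f_b\,dv\ge c_*$. At least half of the mass of $f_b$ then lies outside any ball of a suitable radius $c_*$. It follows that $d\rho T\ge\int|v-u|^2f_b\,dv\ge c_*$. Finally, (2.8) follows from the definition of $K$ and from (2.3). ∎

## 3. Large time behavior in one and two space dimensions

The method is to bound $H$ by its dissipation over a time window. The states with large energy or a large peak are treated separately from the others.

### 3.1. From two functional inequalities to exponential decay

In this subsection $n$ is arbitrary. Let $\Lambda_0=3/c_0$. For $\Lambda\ge\Lambda_0$, fix $L_0(\Lambda)\ge\max\big(\Lambda^2,\,2\int|v|^2\bar\mu\,dv\big)$ such that
$$
h\le E\qquad\text{whenever }K<\Lambda^2\text{ and }E\ge L_0(\Lambda). \tag{3.1}
$$
This is possible by (2.4), because (2.3) gives $\rho\le CK^{2/(d+2)}E^{d/(d+2)}$.

A pair $(\Lambda,L)$ is *admissible* if $\Lambda\ge\Lambda_0$ and $L\ge L_0(\Lambda)$. For such a pair, set
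$$
X=\{E\ge L\}\cup\{K\ge L\},\qquad Z(t)=\int_{\mathbb T}h\mathbf 1_X\,dx,
$$
$$
\omega=\sup_{t\ge t_0}\Big(\sup_{k\ge\Lambda}k^{\frac n{d+2}}\,|\{K(t)\ge k\}|+\Lambda^2\,|\{E(t)\ge L\}|\Big).
$$
On $X$ the state lies outside $\mathcal N$. The next two propositions are proved in Section 5.

**Proposition 3.1 (Poincaré–Wirtinger inequality).** *There are $\tau\ge1$ and $C_L\ge1$, depending on $L$ and $H_*$, and $C_*$, independent of $L$, such that for $t\ge t_0$*
$$
H(t)\le C_L\big(H(t)-H(t+\tau)\big)+\frac{C_*}\tau\int_t^{t+\tau}Z(s)\,ds . \tag{3.2}
$$

**Proposition 3.2 (gain of integrability).** *For every $\eta>0$ there is $\omega_0>0$, depending only on $\eta$, $H_*$ and $\varepsilon$, with the following property. If $\omega\le\omega_0$, then for all $\lambda\in[0,\frac12]$ and $t_1>t_0$,*
$$
\int_{t_0}^{t_1}e^{\lambda(t-t_0)}Z\,dt\le C_0+\eta\int_{t_0}^{t_1}e^{\lambda(t-t_0)}H\,dt . \tag{3.3}
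$$
*The constant $C_0$ depends only on $H_*,p,q,B,t_0$.*

**Lemma 3.3.** *There is $\omega_0>0$, depending only on $H_*$ and $\varepsilon$, such that if $\omega\le\omega_0$ for some admissible pair, then $H(t)\le C_1e^{-\lambda t}$ for $t\ge t_0$. The rate $\lambda>0$ depends only on $H_*$ and $L$. The constant $C_1$ depends only on $H_*,L,p,q,B,t_0$.*

*Proof.* With the constants of (3.2), take $\eta=1/(12C_*)$ and $\lambda=1/(4C_L\tau)$. Let $\omega_0$ be given by Proposition 3.2, and set $J(t_1)=\int_{t_0}^{t_1}e^{\lambda(t-t_0)}H\,dt$.

Let $t_1\ge t_0+\tau$. Since $H$ is nonincreasing and $e^{\lambda\tau}\le2$, we have $J(t_1+\tau)\le3J(t_1)$. A shift in time also gives
$$
\int_{t_0}^{t_1}e^{\lambda(t-t_0)}\big(H(t)-H(t+\tau)\big)dt\le(1-e^{-\lambda\tau})J(t_1)+\tau H_* .
$$
Multiply (3.2) by $e^{\lambda(t-t_0)}$, integrate over $(t_0,t_1)$, and apply (3.3) on $(t_0,t_1+\tau)$. We find
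$$
J(t_1)\le(C_L\lambda\tau+3C_*\eta)J(t_1)+C_L\tau H_*+C_*C_0 .
$$
The first factor equals $\frac12$, so $J$ is bounded. We conclude with $e^{\lambda(t_1-1-t_0)}H(t_1)\le J(t_1)$, and with $H\le H_*$ on $[t_0,t_0+\tau]$. ∎

### 3.2. Unconditional exponential decay

**Theorem 3.4.** *Let $n\in\{1,2\}$. There is $\lambda>0$, depending only on $n,d,\kappa$, such that every solution whose datum satisfies (A1)–(A2) obeys*
$$
H(t)\le C_{p,q,B}\,e^{-\lambda t}\qquad\text{for all }t\ge0 . \tag{3.4}
$$

*Proof.* Let $t\ge t_0$ and $k\ge\Lambda_0$. By (2.8) and Lemma 2.1 iii),
$$
|\{K\ge k\}|\le C_*k^{-\frac2{d+2}}\int_{\{K\ge k\}}\rho\,dx,\qquad\int_{\{K\ge k\}}\rho\,dx\le\frac{CH(t)}{\log k}. \tag{3.5}
$$
Moreover $|\{E\ge L\}|\le\min(d/L,\,CH(t))$. Since $n\le2$, this gives
$$
\omega\le C_*\Big(\frac{H(t_0)}{\log\Lambda}+\Lambda^2\min\big(L^{-1},H(t_0)\big)\Big). \tag{3.6}
$$

We apply Lemma 3.3 twice. First take $t_0=2$, and let $H_*\ge1$ be an upper bound for $H(0)$ in terms of $p$ and $B$. Choosing $\Lambda$ large and then $L$ large ensures $\omega\le\omega_0$. Thus $H$ decays exponentially, with constants depending only on $p,q,B$.

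Now take $H_*=1$, $\Lambda=\Lambda_0$ and $L=L_0(\Lambda_0)$. By the first step and (3.6), there is $t_0$, depending only on $p,q,B$, such that $H(t_0-2)\le1$ and $\omega\le\omega_0$. This time the rate given by Lemma 3.3 depends only on $n,d,\kappa$. For $t\le t_0$ we use $H(t)\le H(0)$. ∎

**Corollary 3.5.** *Under the same assumptions,*
$$
\|f(t)-\mu\|_{L^1}+\|V(t)-V_\infty\|_{L^1}\le C_{p,q,B}\,e^{-\lambda t/2}.
$$

*Proof.* The first term is controlled by the Csiszár–Kullback inequality. For the second, use $|V-V_\infty|\le C(\sqrt h+h)$. This holds in $\mathcal N$ by (2.4), and outside $\mathcal N$ by Lemma 2.1 iii). ∎

In particular, no energy escapes to infinite velocities as $t\to\infty$.

## 4. Large time behavior in higher dimension

### 4.1. Exponential decay under an integrability bound

For $n\ge3$, let $p_c=1+\frac{n-2}{d+2}$. When $n=d=3$, this is $6/5$.

**Theorem 4.1.** *Let $n\ge3$ and assume (A1)–(A2) with $p>p_c$. Then (3.4) holds, with $\lambda$ depending only on $n,d,\kappa$, in each of the following cases.*

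**i)** *One has $\sup_{t\ge0}\iint f(t)^p\le B$.*

**ii)** *One has $H(0)\le\delta$, where $\delta>0$ depends only on $p$ and $B$.*

*Proof.* By (2.5), $\int_{\{K\ge k\}}\rho\,dx\le C_pP(t)k^{1-p}$. Let $\theta=\frac{p-p_c}{2(p-1)}\in(0,1)$. Interpolating this bound with (3.5) gives, for $t\ge t_0$ and $k\ge\Lambda_0$,
$$
k^{\frac n{d+2}}|\{K\ge k\}|\le C_*C_p\,H(t)^\theta P(t)^{1-\theta}k^{-(p-p_c)/2}. \tag{4.1}
$$
In case i), it follows that $\omega$ is small if $\Lambda$ and then $L$ are large. It is also small if $(\Lambda,L)$ is fixed and $H(t_0)$ is small. These are the only consequences of (3.6) used in the proof of Theorem 3.4, so that proof applies.

Case ii) reduces to case i), with a larger $B$, by Proposition 5.4 below. ∎

### 4.2. Slowly relaxing solutions in dimension three

**Theorem 4.2.** *Let $n=d=3$.*

**i)** *For every $\lambda>0$, there is a solution whose datum satisfies (A1)–(A2) for some $p,q,B$, and such that*
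$$
\limsup_{t\to\infty}e^{\lambda t}\|f(t)-\mu\|_{L^1}=\infty .
$$

**ii)** *There is a solution whose datum satisfies (A1), has finite entropy and finite moments of all orders, and such that*
$$
\limsup_{t\to\infty}t^2\|f(t)-\mu\|_{L^1}>0 .
$$

By i) and the Csiszár–Kullback inequality, Theorem 3.4 is false for $n=3$. The solutions contain small cold clouds that the surrounding gas heats too slowly. We first extend a bound of [16] to general envelopes.

**Lemma 4.3.** *Let $d=3$, and let $\phi>0$ satisfy $a^{-7}\le\phi(ar)/\phi(r)\le a^{-11/2}$ for all $r>0$ and $a\ge1$. If $f\le\phi(|v|)$, then $M\le b\,\phi(|v|)$, where $b\ge1$ is an absolute constant.*

*Proof.* Let $R^2=E/\rho=|u|^2+3T$. We claim that $K\le C\phi(R)$.

If $|u|^2\ge48T$, then $|v|\ge R/3$ on the ball $|v-u|^2\le12T$. By Lemma 2.1 i), $f>c_0K$ on part of this ball, and the claim follows.

If $|u|^2<48T$, then $R^2\le51T$. Velocities with $|v|^2<R^2/2$ carry at most half of $E$, so
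$$
\rho R^2=E\le2\int_{|v|^2\ge R^2/2}|v|^2\phi(|v|)\,dv\le CR^5\phi(R).
$$
The claim follows again.

For $|v|\le2R$, we get $M\le K\le C\phi(|v|)$. For $|v|\ge2R$, we have
$$
M\le Ke^{-3|v|^2/(8R^2)}\le C\phi(R)(|v|/R)^{-7}\le C\phi(|v|).\qquad∎
$$

*Proof of Theorem 4.2.* Identify $\mathbb T$ with $[-\frac12,\frac12)^3$. Let $\ell_j=2^{-3^j}$ for $j\ge j_0$, where $j_0$ is large. Let $m_j>0$ satisfy
$$
m:=\sum_jm_j\le\tfrac12,\qquad\sum_jm_j\log(1/\ell_j)<\infty .
$$
Let $\varphi$ be a smooth probability density supported in the unit ball, and set
$$
f_0=(1-m)\mu_\vartheta(v)+\sum_jm_j\ell_j^{-6}\varphi(x/\ell_j)\,\mu(v/\ell_j).
$$
Here $\mu_\vartheta$ is the centered Maxwellian of unit mass whose temperature $\vartheta\in[1,2]$ is fixed by (A1). All moments of $f_0$ are finite, and so is its entropy, by convexity. Moreover $f_0\le C\phi(|v|)$, where
$$
\phi(r)=r^{-11/2}+r^{-6}\sum_j\min\big((r/\ell_j)^{1/2},\ \ell_j/r\big).
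$$
Each term satisfies the hypothesis of Lemma 4.3, and so does the sum.

*Construction of the solution.* Define $f_0^J$ in the same way, keeping only the indices $j\le J$. Let $f^J$ be the solution given by [16]. The quantity $\sup f^J(t)/\phi$ is locally bounded in time. By (2.1), Lemma 4.3 and Gronwall's lemma,
$$
f^J(t)+M^J(t)\le Ce^{bt}\phi(|v|). \tag{4.2}
$$
By Proposition 2.3, the entropies of $f^J$ and $M^J$ are bounded. So both sequences are weakly compact in $L^1$ on finite time intervals.

We use the averaging lemma [7, 8]: if $f^J$ and $(\partial_t+\hat v\cdot\nabla_x)f^J$ are weakly compact in $L^1$, then their averages $\int f^J\chi\,dv$ are strongly compact in $L^1$ for bounded $\chi$. Since (4.2) controls the tails, a subsequence of $V^J$ converges in $L^1$ and almost everywhere.

The bound $f^J\ge e^{-t}\mu_{\vartheta_J}/2$ shows that the limiting density and temperature are positive. By Scheffé's lemma, $M^J$ converges in $L^1_{\rm loc}([0,\infty);L^1_2)$ to the corresponding Maxwellian. By (2.1), $f^J$ then converges in $L^1_2$, locally uniformly in time, to a solution $f$ with datum $f_0$. It satisfies (4.2).

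*Persistence of the clouds.* Fix $j$ and set $R=\ell_j^{2/3}$ and $r=\ell_j^{11/18}$. Since $\ell_{j-1}=\ell_j^{1/3}$, we have $R^6\phi(R)\le C\ell_j^{1/6}$.

Let $\zeta$ be smooth, with $\mathbf 1_{|x|\le1}\le\zeta\le\mathbf 1_{|x|\le2}$, and let $y(t)=\int\zeta(x/r)\rho\,dx$. Then $y(0)\ge m_j$. We use the continuity equation and split the mass flux at $|v|=R$. With (4.2),
$$
|y'|\le\frac Cr\Big(R+r^3e^{bt}\int_{|v|>R}|v|\phi\,dv\Big)\le C\Big(\frac Rr+\frac{r^2}{R^2}\,R^6\phi(R)\,e^{bt}\Big)\le C\ell_j^{1/18}e^{bt}.
$$
Moreover $\int\zeta(x/r)\,dx\le Cr^3$. At time $t_j=\frac1{36b}\log(1/\ell_j)$, we obtain
$$
\|f(t_j)-\mu\|_{L^1}\ge m_j-C\ell_j^{1/36}.
$$

For i), take $m_j=\ell_j^a$ with $0<a<\min(1,\lambda/b)/36$. Then $e^{\lambda t_j}m_j\to\infty$, and $f_0\in L^p$ whenever $6(1-1/p)<a$. For ii), take $m_j=(\log(1/\ell_j))^{-2}$. ∎

## 5. Functional inequalities

We now prove the inequalities used above, for arbitrary $n$.

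### 5.1. A Poincaré–Wirtinger inequality for the square root

Let $\chi(v)=(1,v,|v|^2)\sqrt{\mu(v)}$. For $\phi\in L^2(\mathbb T\times\mathbb R^d)$, write $\bar\phi=\int\phi\,dx$.

**Lemma 5.1.** *One has*
$$
\int_{\mathbb R}\int_{\mathbb T}\Big|\int(S_r\phi-\bar\phi)\chi\,dv\Big|^2dx\,dr\le C\|\phi-\bar\phi\|_{L^2}^2 .
$$

*Proof.* Let $\phi_k(v)$ be the Fourier coefficients of $\phi$ in $x$. For $k\ne0$, view $k$ as a vector of $\mathbb R^d$ and write $v=s\,k/|k|+v'$ with $v'\perp k$. Plancherel's theorem in $s$ and the Cauchy–Schwarz inequality in $v'$ give
$$
\int_{\mathbb R}\Big|\int e^{-2\pi irk\cdot\hat v}\phi_k\chi\,dv\Big|^2dr=\frac1{\kappa|k|}\int_{\mathbb R}\Big|\int\phi_k\chi\,dv'\Big|^2ds\le C\|\phi_k\|_{L^2}^2 .
$$
It remains to sum over $k\ne0$. ∎

**Lemma 5.2.** *For $\tau\ge1$ and $0\le r\le\tau$,*
$$
\big\|\sqrt{f(t+r)}-S_r\sqrt{f(t)}\big\|_{L^2}^2\le6\tau\int_t^{t+\tau}D .
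$$

*Proof.* Let $\phi=\sqrt{f(t)}$, and call $a(r)$ the left-hand side. Apply Jensen's inequality in (2.1) along each characteristic, with the convex function $z\mapsto(\sqrt z-\phi)^2$. This gives
$$
a(r)\le y(r):=\int_0^re^{-(r-s)}\big\|\sqrt{M(t+s)}-S_s\phi\big\|_{L^2}^2\,ds .
$$
By (2.7) and Young's inequality,
$$
y'\le-y+(1+\tau^{-1})a+(1+\tau)D\le\tau^{-1}y+(1+\tau)D .
$$
Gronwall's lemma concludes the proof. ∎

*Proof of Proposition 3.1.* Let $\tau\ge1$ be chosen later, and let $\Delta=H(t)-H(t+\tau)$, so that $\int_t^{t+\tau}D\le\Delta$. Denote by $\operatorname{av}$ the average over $(t,t+\tau)\times\mathbb T$, and set $z=\operatorname{av}(h\mathbf 1_X)$.

We regard $h$ and $\Theta=\int\sqrt M\chi\,dv$ as smooth functions of $V$ on the open convex set
$$
\mathcal O=\{(\rho,j,E):\ \rho>0,\ \rho E>|j|^2\}.
$$
The vector $\Theta$ consists of the conserved variables of $\sqrt{M\mu}$. This function is a Maxwellian with temperature $2T/(1+T)$ and velocity $u/(1+T)$. Its density is $\sqrt\rho$ times a smooth positive function of $(u,T)$. Hence $\Theta$ is a diffeomorphism onto its image, and it is bi-Lipschitz on compact subsets of $\mathcal O$.

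Let $\phi=\sqrt{f(t)}$ and $\Theta_0=\int\bar\phi\chi\,dv$. At time $t+r$, write
$$
\sqrt M-\bar\phi=(\sqrt M-\sqrt f)+(\sqrt f-S_r\phi)+(S_r\phi-\bar\phi).
$$
We have $\|\phi-\bar\phi\|_{L^2}^2\le\|\phi-\sqrt\mu\|_{L^2}^2\le H(t)$. So (2.7) and Lemmas 5.1–5.2 give
$$
\operatorname{av}|\Theta(V)-\Theta_0|^2\le C\big(\tau^{-1}H(t)+\tau\Delta\big). \tag{5.1}
$$

By Lemma 2.1 iii),
$$
\operatorname{av}\big((1+|V-V_\infty|)\mathbf 1_X\big)\le Cz .
$$
Let $z_0>0$ be a small constant depending only on $d$. If $z\ge z_0$, then $H(t)\le H_*z/z_0$, and (3.2) holds.

Suppose that $z<z_0$. The complement $G$ of $X$ in the window then has relative measure at least $\frac12$. Let $\bar V$ be the mean of $V$ over $G$. The conservation laws give $\operatorname{av}V=V_\infty$, so $|\bar V-V_\infty|\le Cz$. As $h$ vanishes to second order at $V_\infty$, we get $h(\bar V)\le Cz$, with $C$ independent of $L$.

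On $G$ we have $E<L$ and $K<L$. By Lemma 2.4, $V$ takes its values there in a compact convex subset of $\mathcal O$, which depends only on $L$ and $H_*$. We expand $h$ around $\bar V$, noting that the linear term has zero mean on $G$. Writing the variance as a double integral and using the bi-Lipschitz bound on $\Theta$, we obtain
$$
\operatorname{av}(h\mathbf 1_G)\le h(\bar V)+C_L\operatorname{av}\big(|V-\bar V|^2\mathbf 1_G\big)\le Cz+C_L\operatorname{av}|\Theta(V)-\Theta_0|^2 .
$$
Together with (5.1) and $H=D+\int h\,dx$, this yields
$$
H(t)-\Delta\le\frac1\tau\int_t^{t+\tau}H\le\Delta+Cz+C_L\big(\tau^{-1}H(t)+\tau\Delta\big).
$$
Here $C_L$ depends only on $L$ and $H_*$. The choice $\tau=\max(1,2C_L)$ proves (3.2), with a new $C_L$. ∎

### 5.2. The gain of integrability

Fix $t_1>t_0$ and $\lambda\in[0,\frac12]$. Set $\sigma=1/(n+1)$ and
$$
[\![\psi]\!]=\int_{t_0}^{t_1}\int_{\mathbb T}e^{\lambda(t-t_0)}\psi\,dx\,dt .
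$$
The next lemma says that particles emitted by a Maxwellian rarely visit a given small set.

**Lemma 5.3.** *Let $\Gamma\subset(t_0,t_1)\times\mathbb T$ have time slices of measure at most $\alpha$. Let $i\in\{0,1\}$, and let $\Psi$ be convex in $z$, with $0\le\Psi(z,v)\le\langle v\rangle^{2i}z$. Suppose that $\Psi(M,v)=0$ for all $v$ when $(t,x)$ lies outside a set $\Sigma$. Then*
$$
\Big[\!\!\Big[\mathbf 1_\Gamma\int\Psi(f,v)\,dv\Big]\!\!\Big]\le2\iint\Psi(f(t_0),v)+C\,\big[\!\big[\mathbf 1_\Sigma\,(\rho+iE)\min\{1,\alpha(1+T^{-n/2})\}^\sigma\big]\!\big].
$$

*Proof.* Multiply (2.2), with $s=t_0$, by $e^{\lambda(t-t_0)}\mathbf 1_\Gamma$ and integrate. Since $\lambda\le\frac12$, the first term is at most $2\iint\Psi(f(t_0),v)$. After a change of variables along characteristics, the second is at most $[\![\mathbf 1_\Sigma\Pi]\!]$, where
$$
\Pi(t,x)=\int_0^\infty e^{-r/2}\int\langle v\rangle^{2i}M(t,x,v)\,\mathbf 1_\Gamma(t+r,x+r\hat v)\,dv\,dr .
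$$
The function $\langle v\rangle^{2i}M$ is at most $C(\rho+iE)$ times the Gaussian density of mean $u$ and covariance $2T\,\mathrm{Id}$. Under this Gaussian law, $x+r\hat v$ has a density on $\mathbb T$ bounded by $C(1+(r\sqrt T)^{-n})$. With $\gamma=\alpha(1+T^{-n/2})$, it follows that
$$
\Pi\le C(\rho+iE)\int_0^\infty e^{-r/2}\min\{1,\gamma(1+r^{-n})\}\,dr .
$$
The integral is at most $2$. If $\gamma\le1$, splitting it at $r=\gamma^\sigma$ shows that it is at most $5\gamma^\sigma$. ∎

*Proof of Proposition 3.2.* Introduce the weight $w=1+|u|^2\mathbf 1_{T\le1}$, and note that $\rho+E\le C\rho w$ where $T\le1$. No constant below depends on $\Lambda$, $L$, $\lambda$ or $t_1$.

*Step 1: large peaks.* Set $m(k)=[\![\rho w\mathbf 1_{K\ge k}]\!]$, and let $k\ge\Lambda$. On the ball $|v-u|^2\le4dT$ we have $w\le C\langle v\rangle^2$. So Lemma 2.1 i) gives
$$
\rho w\le C\int\langle v\rangle^2(f-c_0k)_+\,dv\qquad\text{on }\{K\ge k\}.
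$$
We apply Lemma 5.3 with $i=1$ and
$$
\Psi=\langle v\rangle^2(z-c_0k)_+,\qquad\Gamma=\{K\ge k\},\qquad\alpha=\omega k^{-\frac n{d+2}},\qquad\Sigma=\{K\ge c_0k\}.
$$
Since $c_0k\ge3$, the state lies outside $\mathcal N$ on $\Sigma$, so $\rho+E\le Ch$ there. Given $A\ge1$, we split $\Sigma$ into three parts.

- Where $T>1$, we have $\alpha(1+T^{-n/2})\le2\omega k^{-n/(d+2)}$.
- Where $T\le1$ and $K<Ak$, (2.8) gives $\alpha(1+T^{-n/2})\le C_*A\omega$.
- Where $T\le1$ and $K\ge Ak$, we bound the minimum by $1$.

With $I(k)=\iint\langle v\rangle^2(f(t_0)-c_0k)_+$, we obtain
$$
m(k)\le CI(k)+C\omega^\sigma k^{-\frac{n\sigma}{d+2}}[\![h]\!]+C_*(A\omega)^\sigma m(c_0k)+Cm(Ak). \tag{5.2}
$$

Now set
$$
Y=\int_\Lambda^\infty\Big(\frac k\Lambda\Big)^\varepsilon m(k)\,\frac{dk}k\ \ge\ \big[\!\big[\rho w\log_+(K/\Lambda)\big]\!\big].
$$
By (2.6), $Y$ is finite and $\int_0^\infty k^{\varepsilon-1}I(k)\,dk\le C_0$.

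We integrate (5.2) against $(k/\Lambda)^\varepsilon dk/k$ over $(\Lambda,\infty)$. The second term is integrable because $\varepsilon<1/(2d+4)\le n\sigma/(d+2)$. For the third we use $m(c_0\Lambda)\le C[\![h]\!]$. This gives
$$
Y\le C_0+C_\varepsilon\omega^\sigma[\![h]\!]+C_*(A\omega)^\sigma\big(Y+[\![h]\!]\big)+CA^{-\varepsilon}Y .
$$
Choose $A$ such that $CA^{-\varepsilon}\le\frac14$, and then $\omega_0$ such that $C_*(A\omega_0)^\sigma\le\frac14$. We conclude that
$$
Y\le C_0+C_*C_\varepsilon\,\omega^\sigma[\![h]\!]. \tag{5.3}
$$

*Step 2: large energies.* Let $\Psi=|v|^2(z-\bar\mu(v))_+$. Since $L\ge2\int|v|^2\bar\mu\,dv$, we have $E\le2\int\Psi(f,v)\,dv$ on $\Gamma=\{E\ge L\}$.

We apply Lemma 5.3 with $i=1$ and $\alpha=\omega\Lambda^{-2}$. By Lemma 2.1 ii), we may take for $\Sigma$ the set where the state lies outside $\mathcal N$.

Where $T\le1$ and $K\ge\Lambda^2$, we have $\rho+E\le C\rho w\log(K/\Lambda)$. On the rest of $\Sigma$, (2.8) gives $1+T^{-n/2}\le C_*\Lambda^2$, and $\rho+E\le Ch$. Therefore
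$$
[\![E\mathbf 1_{E\ge L}]\!]\le C+CY+C_*\omega^\sigma[\![h]\!]. \tag{5.4}
$$

*Step 3: conclusion.* We claim that
$$
h\mathbf 1_X\le C_*\big(\rho w\log_+(K/\Lambda)+E\mathbf 1_{E\ge L}\big). \tag{5.5}
$$
At a point of $X$ where $K<\Lambda^2$, we have $E\ge L$, and the claim is (3.1).

Where $K\ge\Lambda^2$, (2.4) and $\rho\ge c_*$ give $h\le C_*\rho\log(K/\Lambda)+E$. This suffices if $E\ge L$. If $E<L$, then $K\ge L$. This forces $T\le1$, since $T>1$ would imply $E\ge\rho\ge K$. Hence $E\le C\rho w$, and (5.5) follows.

Combining (5.3)–(5.5), we get $[\![h\mathbf 1_X]\!]\le C_0+C_*C_\varepsilon\omega^\sigma[\![h]\!]$. Since $\int h\,dx\le H$, this is (3.3) once $\omega_0$ is small enough. ∎

### 5.3. A uniform bound for small entropy

**Proposition 5.4.** *Let $n\ge3$ and $p>p_c$. There is $\delta>0$, depending only on $p$ and $B$, such that $H(0)\le\delta$ implies $\sup_tP(t)\le C_p(1+B)$.*

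*Proof.* Take $\delta\le1$, $t_0=2$, $H_*=1$ and $\lambda=\frac12$. Suppose that $P\le B'$ on $[0,t_1]$, for some $t_1>2$ and a number $B'$ fixed below. By (4.1), for $t\in[2,t_1]$ and $k\ge\Lambda_0$,
$$
|\{K\ge k\}|\le\omega'k^{-\frac n{d+2}},\qquad\omega'=C_p\delta^\theta(B')^{1-\theta}.
$$

Let $m_0(k)=[\![\rho\mathbf 1_{K\ge k}]\!]$. We repeat Step 1 above with $i=0$ and $\Psi=(z-c_0k)_+$, splitting $\Sigma$ only at $K=Ak$. For $k\ge\Lambda_0$, this gives
$$
m_0(k)\le C\iint(f(2)-c_0k)_++C(A\omega')^\sigma m_0(c_0k)+Cm_0(Ak).
$$
We integrate against $k^{p-2}dk$ over $(\Lambda_0,\infty)$, and use $m_0\le[\![\rho]\!]$ on $(0,\Lambda_0)$. All integrals are finite by (2.5). Choose $A$ large, depending on $p$, and then $\delta$ small, depending on $p$ and $B'$. The last two terms are absorbed, and
$$
[\![\rho K^{p-1}]\!]\le C_p\big(P(2)+[\![\rho]\!]\big).
$$

Now $[\![\rho]\!]\le2e^{(t_1-2)/2}$ and $\int M^p\,dv\le\rho K^{p-1}$. So (2.2), with $\Psi=z^p$, yields
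$$
P(t_1)\le P(2)+e^{-(t_1-2)/2}[\![\rho K^{p-1}]\!]\le C_p(1+B)=:B''.
$$
The number $B''$ does not depend on $B'$, and we may assume that it bounds $P$ on $[0,2]$.

Take $B'=e^{b_p}B''$. If $P\le B''$ on $[0,j]$, then $P\le B'$ on $[0,j+1]$ by (2.5). The estimate above then gives $P\le B''$ on $[0,j+1]$, and we conclude by induction on $j$. ∎

## 6. Conclusion

We have proved that solutions of the BGK equation with arbitrarily large data relax exponentially fast in one and two space dimensions, at a rate independent of the datum. The argument compares the square root of the solution with free transport, and uses a lower bound on the pressure to disperse concentrated states.

In three dimensions, cold clouds rule out such a general statement, while a bound in $L^p$ with $p>6/5$ restores it. Our slowly relaxing solutions have unbounded data. We do not know whether every bounded, rapidly decaying datum leads to exponential convergence in dimension three. By Theorem 4.1, a counterexample would have to be unbounded in time in every $L^p$ with $p>6/5$.

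## References

[1] G.-C. Bae, G. Ko, D. Lee and S.-B. Yun, *Large amplitude problem of BGK model: relaxation to quadratic nonlinearity*, preprint, 2023.

[2] P. L. Bhatnagar, E. P. Gross and M. Krook, *A model for collision processes in gases. I*, Phys. Rev. 94 (1954).

[3] C. Cancès, C. Chainais-Hillairet, M. Herda and S. Krell, *Large time behavior of nonlinear finite volume schemes for convection-diffusion equations*, arXiv:1911.04962.

[4] J. A. Carrillo, D. Koo and S. Song, *Conditional hypocoercivity for nonlinear kinetic Fokker–Planck equations*, arXiv:2607.26616.

[5] L. Desvillettes, *Convergence to equilibrium in large time for Boltzmann and B.G.K. equations*, Arch. Ration. Mech. Anal. 110 (1990).

[6] L. Desvillettes and C. Villani, *On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation*, Invent. Math. 159 (2005).

[7] R. J. DiPerna and P.-L. Lions, *On the Cauchy problem for Boltzmann equations: global existence and weak stability*, Ann. of Math. 130 (1989).

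[8] F. Golse, P.-L. Lions, B. Perthame and R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988).

[9] M. P. Gualdani, S. Mischler and C. Mouhot, *Factorization of non-symmetric operators and exponential H-theorem*, Mém. Soc. Math. Fr. 153 (2017).

[10] D. Han-Kwan and M. Léautaud, *Geometric analysis of the linear Boltzmann equation I. Trend to equilibrium*, Ann. PDE 1 (2015).

[11] A. Haraux, *Une remarque sur la stabilisation de certains systèmes du deuxième ordre en temps*, Portugal. Math. 46 (1989).

[12] J. Lu, *A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics*, arXiv:2605.01933.

[13] P. Monmarché, *Nesterov acceleration for the Wasserstein minimization of displacement-convex free energies*, arXiv:2605.13186.

[14] C. Mouhot, *Quantitative lower bounds for the full Boltzmann equation, Part I: periodic boundary conditions*, Comm. Partial Differential Equations 30 (2005).

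[15] B. Perthame, *Global existence to the BGK model of Boltzmann equation*, J. Differential Equations 82 (1989).

[16] B. Perthame and M. Pulvirenti, *Weighted $L^\infty$ bounds and uniqueness for the Boltzmann BGK model*, Arch. Ration. Mech. Anal. 125 (1993).

[17] L. Saint-Raymond, *From the BGK model to the Navier–Stokes equations*, Ann. Sci. École Norm. Sup. 36 (2003).

[18] C. Villani, *Hypocoercivity*, Mem. Amer. Math. Soc. 202 (2009).

[19] S.-B. Yun, *Cauchy problem for the Boltzmann-BGK model near a global Maxwellian*, J. Math. Phys. 51 (2010).
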